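# THE GLOBAL ERROR OF THE NPMLE OF A LOG-CONCAVE OR $k$-MONOTONE DENSITY AND THE EFFECT OF THE BOUNDARY

Claude

*Autonomous unpublished manuscript*

We prove central limit theorems for the $L_p$-error of the nonparametric maximum likelihood estimator of a log-concave density, and of a $k$-monotone density for every $k\ge2$, including the convex case $k=2$. In the log-concave model the result holds for all $p\ge1$. In the $k$-monotone model it holds if and only if $p<2+1/(2k)$; for larger $p$ the inconsistency at zero dominates the fluctuations. For $p=1$ the fluctuations are of order $n^{-1/2}$, and the limiting variance does not depend on the density. The proofs rest on an energy inequality which shows that the influence of distant observations decays exponentially.

**1. Introduction.** Shape constraints lead to density estimators that need no tuning parameter. For such an estimator one would like to know the distribution of the error at a point, the distribution of the global error, and the role of the boundary of the support. For the NPMLE $\hat f_n$ of a decreasing density, all three questions have been answered. Groeneboom [12] found that

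$$n^{1/6}\{n^{1/3}\|\hat f_n-f\|_1-M(f)\}\to N(0,\sigma^2),\tag{1.1}$$

with a variance that is free of $f$; a complete proof is in [13]. The estimator is inconsistent at zero [21]. Kulikov and Lopuhaä [19] analyzed this boundary effect, and in [18] they extended (1.1) to the $L_p$-error for $p<5/2$, beyond which the boundary takes over. Durot [9] treated general monotone models. All these results use the switching relation, which expresses the estimator through the location of a maximum.

No such relation is available for convex, $k$-monotone or log-concave densities. Pointwise limits were obtained by Groeneboom, Jongbloed and Wellner [14, 15] for convex densities, and in [2] for log-concave densities. The pointwise theory of Balabdaoui and Wellner [3] for $k$-monotone densities is conditional on a conjecture about splines, which we do not use. Inconsistency at zero in the convex case was shown in [1]. For global errors there are rates of convergence: see [6, 10, 16] for the Hellinger distance, and [7] and the recent preprint [22] for the supremum distance. To our knowledge, no limit distribution for an $L_p$-error has been established in any of these models. One obstacle is that the limit process is defined only implicitly (see the discussion in [8]), whereas a result like (1.1) requires a bound on its long-range dependence.

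We prove that

$$n^{1/(4k+2)}\Big\{n^{kp/(2k+1)}\int|\hat f_n-f|^p-M_p(f)\Big\}\to N(0,v_p^2(f)),\qquad v_p^2(f)>0.\tag{1.2}$$

The integral runs over the whole support. For the log-concave NPMLE, (1.2) holds with $k=2$ and all $p\ge1$. For the $k$-monotone NPMLE it holds precisely when $p<2+1/(2k)$. Thus the exponent $5/2$ of [18] is the first member of a sequence, and the exponent for convex densities is $9/4$.

Our replacement for the switching relation is the following observation. The estimator solves an obstacle problem of order $2k$. The difference of two solutions has one sign at the knots of the first and the opposite sign at the knots of the second, so it has many zeros. A Poincaré inequality then turns an energy estimate into exponential decay. The sign property already appears in the uniqueness proof of [14]. Local energy estimates and their iteration over scales are classical in elliptic theory; see [11], and [5] for equations of higher order.

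Section 2 introduces the obstacle problem and the limit process. Asymptotic normality is proved in Section 3, and Section 4 shows that the restriction on $p$ is sharp. The proofs of the lemmas are collected in Section 5.

**2. Preliminaries.** Let $F_n$ be the empirical distribution function of a sample $X_1,\dots,X_n$ from a density $f$ with distribution function $F$. We consider two models.

In model (M), $k\ge2$ and $f$ is $k$-monotone on $S=[0,\infty)$, that is, a mixture of the densities proportional to $(t-x)_+^{k-1}$, $t>0$. The NPMLE $\hat f_n$ is a finite mixture of this kind, and by [4],

$$R_n(t)=\int_0^t\frac{(t-x)^{k-1}}{(k-1)!}\Big(dx-\frac{dF_n(x)}{\hat f_n(x)}\Big)\ge0,\tag{2.1}$$

with equality at the knots of $\hat f_n$.

In model (L), $f$ is log-concave on $S=\mathbb R$, and we put $k=2$. By Theorem 2.4 in [7], $\log\hat f_n$ is piecewise linear between the extreme observations. On that interval its distribution function $\hat F_n$ satisfies

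$$R_n(t)=\int_{-\infty}^t(F_n-\hat F_n)(x)\,dx\ge0,\tag{2.2}$$

with equality at the knots of $\log \hat f_n$.

After rescaling, both characterizations take the same form. Let $X$ be a locally bounded measurable function on an interval, and let $a$ and $m$ be measurable with values in $[1/2,2]$. A pair of continuous functions $(z,R)$ is a *solution with data* $(X,a,m)$ if, in the sense of distributions:

(S1) $\mu=(-1)^kz^{(k)}+m$ is a nonnegative measure.

(S2) $R^{(k)}=az-X'$.

(S3) $R\ge0$, and $R=0$ on the support of $\mu$.

Points of this support are called knots. The solution is *standard* if $a=m=1$. For $N\ge1$, it is *$N$-regular* on an interval $J$ if $|z|\le N$ and $|z'|\le N$ on $J$, each unit subinterval has $\mu$-mass at most $N$, and each subinterval of length $N$ contains a knot.

Write $I_r=(-r,r)$. Let $\lambda(X,J)$ be one plus the largest oscillation of $X$ on a subinterval of $J$ of length at most one. In the deterministic lemmas, constants depend only on $k$. The first lemma turns a crude bound on a long interval into a sharp local bound.

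LEMMA 2.1. *There are $\theta,C_0,C>0$ with the following property. Let $(z,R)$ be a solution on $I_{2r}$ and put $\lambda=\lambda(X,I_{2r})$. If $r^k\ge C_0\lambda$ and $\int_{I_{2r}}z^2\le\theta r^{2k+1}$, then the solution is $C\lambda$-regular on $I_r$.*

The second lemma says that regular solutions are determined by the nearby data.

LEMMA 2.2. *Let $r\ge1$. Consider two standard solutions that are $N$-regular on $I_{2r}$, and whose data differ by at most $\varepsilon\le1$ on $I_{2r}$. Then their first components satisfy*

$$\int_{I_r}(z_1-z_2)^2\le CrN^2\big(e^{-r/(CN)}+\varepsilon^{4/3}\big).$$

We construct the limit process from periodic problems. Let $X$ be continuous and $r\ge1$. Continue $X$ from the window $[t-r,t+r]$ to $\mathbb R$ with periodic increments, and let $s$ be its mean slope. Let $y$ be the $2r$-periodic function with mean zero and $y^{(k)}=X'-s$. Among periodic $U\ge y$, minimize

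$$\tfrac12\int(U^{(k)})^2+\int(U-y),\tag{2.3}$$

where the integrals are over one period. The functional is coercive and has a unique minimizer. Put $Z_{r,t}=U^{(k)}+s$. By the variational inequality for $U$, the pair $(Z_{r,t},U-y)$ is a standard solution on $\mathbb R$ for the continued data. It depends only on the increments of $X$ in the window.

LEMMA 2.3. (i) *Let $\lambda=\lambda(X,[t-r,t+r])$. The integral of $Z_{r,t}^2$ over a period is at most $C\lambda^2r$. If $r^k\ge C\lambda$, the periodic solution is $C\lambda$-regular on $\mathbb R$.*

(ii) *Let $X=W+\int_0^\cdot h$, where $W$ is two-sided Brownian motion and $h$ is bounded. There is a continuous process $Z^h$ such that for all $q\ge1$, all $t$ and all $r\ge(1+\|h\|_\infty)^{1+1/(2k)}$,*

$$\Big\|\sup_{|u-t|\le r/2}|Z^h(u)-Z_{r,t}(u)|\Big\|_{L^q}\le C_qr^{-q}.\tag{2.4}$$

(iii) *The process $Z=Z^0$ is stationary and ergodic, and $\sup_{[0,1]}|Z|$ has all moments. It is the first component of a standard solution on $\mathbb R$ with data $W$.*

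For $k=2$, the uniqueness theorem of [14] and Brownian scaling identify the law of $Z(0)$ with that of $24^{-1/5}H''(0)$, where $H$ is the invelope of integrated Brownian motion plus $t^4$. For $p\ge1$ define

$$\sigma_p^2=\int_{\mathbb R}\operatorname{Cov}(|Z(0)|^p,|Z(t)|^p)\,dt,\qquad b_p=pE\big[|Z(0)|^{p-1}\operatorname{sgn}Z(0)\big].$$

LEMMA 2.4. *We have $P\{Z(0)=0\}=0$ and $b_p^2<\sigma_p^2<\infty$. Moreover, $S_T=\int_0^T|Z|^p$ satisfies $\operatorname{Var}(S_T)/T\to\sigma_p^2$ and $\operatorname{Cov}(S_T,W(T))/T\to b_p$ as $T\to\infty$.*

We write $U_n\prec V_n$, or $U_n=O_\prec(V_n)$, if $P\{|U_n|\le n^\gamma V_n\}\to1$ for every $\gamma>0$. If there is a further index, the bound is required simultaneously for all its values. By the Hungarian embedding [17], we may assume that there is a Brownian motion $B$ on $\mathbb R$, depending on $n$, such that uniformly in $x$,

$$\pm(F_n-F)(x)=n^{-1/2}\Big\{\int_{-\infty}^x\sqrt f\,dB-\xi F(x)\Big\}+O_\prec(n^{-1}),\qquad \xi=\int\sqrt f\,dB.\tag{2.5}$$

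We take the plus sign in model (M) and the minus sign in model (L). Together with the modulus of continuity of Brownian motion, this gives, uniformly over intervals $J$,

$$(F_n-F)(J)\prec(F(J)/n)^{1/2}+n^{-1}.\tag{2.6}$$

**3. Asymptotic normality.** Define the curvature of $f$ by $\kappa=(-1)^kf^{(k)}$ in model (M), and by $\kappa=-f(\log f)''$ in model (L). We assume:

(C1) The density $f$ is $k+1$ times continuously differentiable on $S$, and $f$ and $\kappa$ are positive on $S$.

(C2) For every $\varepsilon>0$, we have $\int f^\varepsilon<\infty$ and

$$\sup_Sf^\varepsilon\Big(\frac{|f'|}f+\frac{|\kappa'|}\kappa+\frac\kappa f+\frac f\kappa\Big)<\infty.$$

Finite mixtures of exponential densities satisfy these conditions in model (M), for every $k$. In model (L) they hold for normal densities, and more generally for $e^{-P}$ with $P$ a polynomial and $P''>0$. Put

$$\delta=n^{-1/(2k+1)},\qquad\alpha=(f^k\kappa)^{1/(2k+1)},\qquad d=(f/\kappa^2)^{1/(2k+1)},$$

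so that $\alpha^2d=f$, and define

$$T_n=\delta^{-1/2}\Big\{\delta^{-kp}\int_S|\hat f_n-f|^p-E|Z(0)|^p\int_S\alpha^p\Big\}.$$

THEOREM 3.1. *Assume* (C1) *and* (C2). *Let $1\le p<\infty$ in model* (L), *and $1\le p<2+1/(2k)$ in model* (M). *Then $T_n$ converges in distribution to $N(0,v_p^2)$, where*

$$v_p^2=\sigma_p^2\int_S\alpha^{2p-2}f-b_p^2\Big(\int_S\alpha^{p-1}f\Big)^2>0.$$

REMARK 3.1. For $p=1$ the theorem reads

$$\sqrt n\Big\{\|\hat f_n-f\|_1-n^{-k/(2k+1)}E|Z(0)|\int_S(f^k\kappa)^{1/(2k+1)}\Big\}\to N(0,\sigma_1^2-b_1^2).$$

The variance depends only on $k$. In particular, it is the same for convex and for log-concave densities. The term $b_p^2$ comes from the Brownian bridge in (2.5). It has no counterpart for decreasing densities, where the pointwise limit is symmetric.

To prove the theorem we rescale around a point $x$. Put $\delta_x=\delta d(x)$ and $A_x=\delta^k\alpha(x)$, so that

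$$A_x=\kappa(x)\delta_x^k,\qquad A_x^2\delta_x=f(x)/n.$$

With $x_t=x+t\delta_x$, let $E_x(t)=(A_x\delta_x)^{-1}\{(F_n-F)(x_t)-(F_n-F)(x)\}$. In model (M), define

$$z_x(t)=\frac{(\hat f_n-f)(x_t)}{A_x},\quad a(t)=\frac{f(x)}{\hat f_n(x_t)},\quad m(t)=\frac{\kappa(x_t)}{\kappa(x)},\quad X(t)=\int_0^ta\,dE_x.$$

In model (L), define

$$z_x(t)=\frac{f(x)}{A_x}\log\frac{f(x_t)}{\hat f_n(x_t)},\quad a(t)z_x(t)=\frac{(f-\hat f_n)(x_t)}{A_x},\quad m(t)=\frac{(\kappa/f)(x_t)}{(\kappa/f)(x)},\quad X=-E_x.$$

Here $a(t)$ lies between $f(x_t)/f(x)$ and $\hat f_n(x_t)/f(x)$. By (2.1) and (2.2), conditions (S1)–(S3) hold, with $R(t)$ a positive multiple of $R_n(x_t)$. A crude global rate is enough to start Lemma 2.1.

LEMMA 3.1. *Under* (C1) *and* (C2), $H_n^2=\int(\hat f_n^{1/2}-f^{1/2})^2\prec n^{-2/3}$.

LEMMA 3.2. *Assume* (C1) *and* (C2). *Let $r=n^\eta$ with $\eta>0$ sufficiently small. Let $D_n=\{f\ge n^{-3/5}\}$ in model* (L), *and $D_n=\{f\ge n^{-3/5}\}\cap[\delta r^2,\infty)$ in model* (M).

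(i) *With probability tending to one, for all $x\in D_n$ the pair $(z_x,R)$ is a solution on $I_{4r}$. It is $N$-regular there, with $N\prec1$.*

(ii) *In model* (M), *$\hat f_n(0)\prec1$ and $\int_0^{\delta r^2}(\hat f_n-f)^2\prec r^2/n$.*

PROOF OF THEOREM 3.1. Throughout, $\eta$ is fixed and as small as needed. Cover $D_n$ by consecutive blocks $[x_j,x_{j+1}]$, $j=1,\dots,J$, starting from its left endpoint, with $x_{j+1}=x_j+r\delta_{x_j}$. A subscript $j$ will indicate evaluation at $x_j$.

Condition (C2) has the following consequences. We have $\delta_j\prec n^{-2/(5(2k+1))}$ and $J=O(n)$. Within distance $4r\delta_j$ of $x_j$, the functions $f$ and $\kappa$ vary by a factor $1+O_\prec(r\delta_j)$. Finally, $\alpha^pd^q$ and $fd^q$ are bounded and integrable for $0\le q\le2$. These facts justify the Riemann sum approximations below.

*Step 1: the region outside the blocks.* Let $G_n$ be the uncovered part of $S$ on which $f<n^{-3/5}$. By Lemma 3.2, $\hat f_n\le2f$ on the blocks and $\hat f_n\ge f/2$ there. Since $\hat f_n$ is unimodal, $\sup_{G_n}\hat f_n\prec n^{-3/5}$. Also $F(G_n)\prec n^{-3/5}$ by (C2), so that

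$$\int_{G_n}|\hat f_n-f|\le H_n^2+2H_nF(G_n)^{1/2}\prec n^{-3/5}.$$

Hence $\int_{G_n}|\hat f_n-f|^p\prec n^{-3p/5}$, which is negligible because $\delta^{kp+1/2}\ge n^{-p/2}$. Similarly,

$$\int_S\alpha^p-\sum_jr\delta_j\alpha_j^p=O_\prec(\delta r^2+n^{-3/10})=o(\delta^{1/2}).$$

Put $\Delta_n=\int_0^{\delta r^2}|\hat f_n-f|^p$ in model (M), and $\Delta_n=0$ in model (L). With $\omega_j=\delta^{-1/2}\delta_j\alpha_j^p$, we have obtained

$$T_n=T_n^\circ+\delta^{-kp-1/2}\Delta_n+o_p(1),\tag{3.1}$$

where

$$T_n^\circ=\sum_j\omega_j\int_0^r\Big\{\Big|\frac{(\hat f_n-f)(x_j+t\delta_j)}{A_j}\Big|^p-E|Z(0)|^p\Big\}dt.$$

By Lemma 3.2(ii), we have $\Delta_n\prec r^2\delta^{kp+1}$ for $p\le2$, using Hölder's inequality. For $p\ge2$ we have $\Delta_n\prec r^2\delta^{2k+1}$. So the middle term in (3.1) is negligible when $kp+1/2<2k+1$, that is, when $p<2+1/(2k)$. It remains to show that $T_n^\circ\to N(0,v_p^2)$. We do this for all $p\ge1$, in both models.

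*Step 2: comparison with the limit process.* Let $B_j(t)=\delta_j^{-1/2}\{B(x_j+t\delta_j)-B(x_j)\}$, and let $Z_j$ be the process of Lemma 2.3 driven by $B_j$. Put $c_j=(f_j\delta_j)^{1/2}$.

Consider the solution $(z_j,R)$ on $I_{4r}$. Since $z_j\prec1$ and $A_j/f_j\prec\delta_j^k$, both $a-1$ and $m-1$ are $O_\prec(r\delta_j)$. In model (M), $a$ is monotone, so its total variation satisfies the same bound. The error in (2.5) contributes $O_\prec((nA_j\delta_j)^{-1})=O_\prec(\delta_j^k)$ to $E_{x_j}$. Integration by parts therefore gives

$$X(t)=B_j(t)-c_j\xi t+O_\prec(r^2\delta_j),\qquad t\in I_{4r}.$$

Let $\zeta$ solve $(-1)^k\zeta^{(k)}=m-1$ with zero initial values at $0$. Then $|\zeta|+|\zeta'|\prec r^{k+1}\delta_j$. Define

$$\tilde z=z_j+\zeta+c_j\xi,\qquad\tilde X(t)=X(t)+\int_0^t(\tilde z-az_j).$$

The pair $(\tilde z,R)$ is a standard solution with data $\tilde X$. It is $N$-regular with $N\prec1$, and $\tilde X-B_j\prec r^{k+2}\delta_j$ on $I_{4r}$.

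Apply Lemma 2.2 to this solution and to the periodic solution for $B_j$ on $[-4r,4r]$, which is regular by Lemma 2.3(i). Then use (2.4) with $q$ large. This yields, uniformly in $j$,

$$\int_0^r(\tilde z-Z_j)^2\prec r(r^{k+2}\delta_j)^{4/3}.$$

All functions involved are $O_\prec(1)$. Thus replacing $|\hat f_n-f|/A_j$ by $|Z_j-c_j\xi|$ changes the $j$th integral in $T_n^\circ$ by $O_\prec(r^{k+3}\delta_j^{2/3})$. The total error is

$$O_\prec\Big(r^{k+2}\delta^{1/6}\int_S\alpha^pd^{2/3}\Big)=o_p(1).$$

*Step 3: the bridge term.* Write $g(z)=p|z|^{p-1}\operatorname{sgn}z$ and $\Omega(z,u)=\sup_{|v|\le u}|g(z+v)-g(z)|$. Then

$$\big||z-u|^p-|z|^p+ug(z)\big|\le|u|\,\Omega(z,|u|).$$

By Lemma 2.4, $E\Omega(Z(0),u)\to0$ as $u\downarrow0$, also when $p=1$. Furthermore, $\max_jc_j\to0$ and

$$\sum_j\omega_jc_jr\to K:=\int_S\alpha^{p-1}f.$$

On each event $\{|\xi|\le C\}$, the sum of the remainders therefore tends to zero in mean. By the ergodic theorem, $r^{-1}\int_0^rg(Z)\to b_p$ in mean. Finally, $\xi=\sum_jc_jB_j(r)+o_p(1)$. Consequently,

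$$T_n^\circ=\sum_j\big\{\omega_j(S_j-ES_j)-b_pKc_jB_j(r)\big\}+o_p(1),\qquad S_j=\int_0^r|Z_j|^p.\tag{3.2}$$

*Step 4: the central limit theorem.* Let $r'=r^{1/4}$. In $S_j$, replace $Z_j(t)$ by the value at $t$ of the periodic solution for $B_j$ on $[t-r',t+r']$. By (2.4) with $q$ large, the total error is negligible.

The contributions of $t\in[0,r']\cup[r-r',r]$ now form a 2-dependent sequence with variances $O(r'^2)$. Since

$$\sum_j\omega_j^2r\to\int_S\alpha^{2p}d=\int_S\alpha^{2p-2}f,$$

their centered weighted sum has variance $O(r'^2/r)$ and can be dropped. The remaining terms in (3.2) are independent. By Lemma 2.4 and $\sum_jc_j^2r\to1$, their total variance tends to

$$\sigma_p^2\int_S\alpha^{2p-2}f-2b_p^2K^2+b_p^2K^2=v_p^2.$$

The sum of their fourth moments is at most $Cr^4\sum_j(\omega_j^4+c_j^4)=O(r^3\delta)$, which tends to zero. Lyapunov's theorem gives $T_n^\circ\to N(0,v_p^2)$. By the Cauchy–Schwarz inequality and Lemma 2.4,

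$$v_p^2\ge(\sigma_p^2-b_p^2)\int_S\alpha^{2p-2}f>0.\qquad\square$$

REMARK 3.2. In model (L), Lemma 3.1 holds for every log-concave $f$, and Steps 2–4 use only local properties of $f$. Suppose that, on a neighborhood of a compact interval, $f$ is positive and three times continuously differentiable with $(\log f)''<0$. Then the theorem holds for all $p\ge1$ with $S$ replaced by that interval, and (C2) is not needed. The only change in the proof is that the part of $\xi$ coming from outside the interval enters (3.2) as one more independent normal term.

**4. The effect of the boundary.** In model (M), the restriction on $p$ is caused by the interval of length of order $1/n$ next to the origin.

THEOREM 4.1. *Consider model* (M) *under* (C1) *and* (C2), *and let $p_k=2+1/(2k)$.*

(i) *If $p=p_k$, then $T_n$ does not converge in distribution to $N(0,v_p^2)$.*

(ii) *If $p>p_k$, then $T_n\to\infty$ in probability. More precisely,*

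$$n\Big\{\int_S|\hat f_n-f|^p-\delta^{kp}E|Z(0)|^p\int_S\alpha^p\Big\}$$

*is bounded below by a positive constant with probability arbitrarily close to one for large $n$, and it is $O_p(n^\gamma)$ for every $\gamma>0$.*

PROOF. Formula (3.1) and the convergence of $T_n^\circ$ hold for all $p$. The middle term of (3.1) equals $n\Delta_n\delta^{-k(p-p_k)}$, and $n\Delta_n\prec r^2$, where $\eta$ can be taken arbitrarily small. We claim that

$$\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}P\{n\Delta_n\le\varepsilon\}=0.\tag{4.1}$$

This gives (ii) at once. It also gives (i), since then $E\arctan T_n-E\arctan T_n^\circ$ stays away from zero.

Fix $\gamma>0$. Because $\hat f_n$ is decreasing and $f\le f(0)$, for large $n$ the event $n\Delta_n<\gamma^{p+1}$ implies $\hat f_n\le f(0)+\gamma$ on $[\gamma/n,\infty)$. By (2.1), it then implies

$$\sum_{i:\,nX_i\ge\gamma}(t-nX_i)_+^{k-1}\le(f(0)+\gamma)\,t^k/k\qquad\text{for all }t>0.$$

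The points $nX_i$ converge to a Poisson process $\Pi$ with rate $f(0)$. Restrict to $t\le L$, and let $n\to\infty$, then $\gamma\downarrow0$, then $L\to\infty$. We find that the limit in (4.1) is at most the probability that

$$Y(t)=\int_0^t(t-u)^{k-1}\{\Pi(du)-f(0)\,du\}\le0\qquad\text{for all }t>0.$$

As $t\to\infty$, the ratio $Y(t)/t^{k-1/2}$ has a nondegenerate centered normal limit. Its upper limit is a tail variable of $\Pi$, so it is positive almost surely. This proves (4.1). $\square$

We do not identify the limit distribution for $p\ge p_k$.

**5. Proofs.** We begin with three elementary estimates and the energy inequality.

LEMMA 5.1. *Let $J$ be an interval of length $\ell$, and let $J^*$ be the concentric interval of length $3\ell/2$.*

(i) *If* (S1) *holds on $J$ and $J$ contains no knot, then $\int_Jz^2\ge\ell^{2k+1}/C$.*

(ii) *If* (S1) *holds on $J^*$, then*

$$\ell^{k-1}\mu(J)+\sup_J|z|+\ell\sup_J|z'|\le C\big(\ell^k+\ell^{-1/2}\|z\|_{L^2(J^*)}\big).$$

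(iii) *Suppose that $X$ has oscillation at most $\varepsilon$ on intervals of length $\tau$. Then $X'=y_0^{(k)}+g$, with $y_0$ continuous, $|y_0|\le C\varepsilon\tau^{k-1}$ and $|g|\le C\varepsilon/\tau$, at all points at distance more than $\tau$ from the ends of the domain.*

PROOF. For a smooth $\psi$ with compact support, (S1) gives $\int\psi\,d\mu-\int\psi m=\int\psi^{(k)}z$. A nonnegative bump function at scale $\ell$ yields (i), and also the bound on $\mu(J)$ in (ii). On $J$, the function $z$ is a polynomial of degree less than $k$ plus a $k$-fold primitive of $\pm(\mu-m)$. The primitive and its derivative are controlled by $\mu(J)+\ell$, because $k\ge2$. Equivalence of norms for polynomials completes (ii).

For (iii), let $y^{(k-1)}=X$. Convolve $y$ at scale $\tau$ with a smooth kernel on $[-1,1]$ that has integral one and vanishing moments of orders $1,\dots,k-1$. Call the result $y_1$, and take $y_0=y-y_1$ and $g=y_1^{(k)}$. Both bounds follow from Taylor's formula. $\square$

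LEMMA 5.2. *Let $w\ge2k\ell$ and $I=I_{\rho+w}$. Let $u\in L^2(I)$ be such that $\nu=(-1)^ku^{(k)}$ is a measure. Let $V$ satisfy $V^{(k)}=au+g$ on $I$, where $1/2\le a\le2$ and $|g|\le\gamma$. Suppose that:*

(a) *each subinterval of length $\ell$ contains a point at which $|V|\le\varepsilon$;*

(b) *$V\nu\le\varepsilon\nu^*$ for a nonnegative measure $\nu^*$.*

*Then*

$$\int_{I_\rho}u^2\le C\frac\ell w\int_Iu^2+C|I|(\gamma^2+\varepsilon^2\ell^{-2k})+C\varepsilon\nu^*(I).$$

PROOF. Each subinterval of length $2k\ell$ contains $k$ points, at mutual distance at least $\ell$, at which $|V|\le\varepsilon$. On such an interval, subtract from $V$ its Taylor polynomial of degree $k-1$, and bound that polynomial by Lagrange interpolation at these points. Summing over a cover of $I$, we get for $j<k$

$$\|V^{(j)}\|\le C\ell^{k-j}\big(\|V^{(k)}\|+\varepsilon\ell^{-k}|I|^{1/2}\big),\tag{5.1}$$

with norms in $L^2(I)$.

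Choose a smooth $\chi$ with values in $[0,1]$ and compact support in $I$, equal to one on $I_\rho$, and with $|\chi^{(j)}|\le Cw^{-j}$. By (b),

$$\int(\chi V)^{(k)}u=\int\chi V\,d\nu\le\varepsilon\nu^*(I).$$

Leibniz's rule gives

$$\int\chi au^2\le\varepsilon\nu^*(I)+\gamma\int\chi|u|+C\sum_{j<k}w^{j-k}\|V^{(j)}\|\,\|u\|.$$

Insert (5.1), and use $\gamma|u|\le u^2/4+\gamma^2$. $\square$

PROOF OF LEMMA 2.1. Fix a point of $I_r$ and move it to the origin. We show that if $\theta$ is small and $C_0$ is large, then for $s\le r$ with $s^k\ge C_0\lambda$,

$$\int_{I_s}z^2\le\theta s^{2k+1}\quad\text{implies}\quad\int_{I_{s/2}}z^2\le\theta(s/2)^{2k+1}.\tag{5.2}$$

By Lemma 5.1(i), each subinterval of $I_s$ of length $\ell=C\theta^{1/(2k+1)}s$ contains a knot. Decompose $X'$ by Lemma 5.1(iii) with $\tau=1$, and put $V=R+y_0$. Then $V^{(k)}=az-g$ and $|g|\le C\lambda$. By (S3), $|V|\le C\lambda$ at the knots and $V\ge-C\lambda$ everywhere. Hence

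$$V(\mu-m)\le C\lambda(\mu+m).$$

Lemma 5.1(ii) gives $\mu(I_{2s/3})\le Cs$. Apply Lemma 5.2 with $u=z$, $\rho=s/2$ and $w=s/6$. For small $\theta$ and large $C_0$ we have $1\le\ell\le w/(2k)$, and we obtain

$$\int_{I_{s/2}}z^2\le C\theta^{1/(2k+1)}\,\theta s^{2k+1}+C\lambda^2s.$$

Choosing first $\theta$ and then $C_0$ proves (5.2).

Iterate (5.2) from $s=r$ until $C_0\lambda\le s^k<2^kC_0\lambda$. At this scale, Lemma 5.1 shows that $I_s$ contains a knot, and that $|z|$, $|z'|$ and the mass of $\mu$ on $I_{2s/3}$ are at most $Cs^k\le C'\lambda$. The center was arbitrary, so the lemma follows. $\square$

PROOF OF LEMMA 2.2. Denote the data by $X^{(1)}$ and $X^{(2)}$. Decompose $(X^{(1)}-X^{(2)})'$ by Lemma 5.1(iii) with $\tau=\varepsilon^{1/3}$. Then $|y_0|\le C\varepsilon^{4/3}$ and $|g|\le C\varepsilon^{2/3}$ on $I_{2r-1}$. If $\varepsilon=0$, take $y_0=g=0$.

Put $u=z_1-z_2$ and $V=R_1-R_2+y_0$. Then $V^{(k)}=u-g$ and $\nu=\mu_1-\mu_2$. The function $R_1-R_2$ is nonpositive at the knots of the first solution and nonnegative at those of the second. So it has a zero in each interval of length $N$, and

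$$V\nu\le C\varepsilon^{4/3}(\mu_1+\mu_2).$$

Apply Lemma 5.2 with $\ell=N$ and $w=C_1N$, where $C_1$ is a large constant. For $\rho+w\le2r-1$ it gives

$$\int_{I_\rho}u^2\le\frac12\int_{I_{\rho+w}}u^2+CrN\varepsilon^{4/3}.$$

Iterate $\lfloor(r-1)/w\rfloor$ times from $\rho=r$, and use $|u|\le2N$. $\square$

PROOF OF LEMMA 2.3. (i) We have $|s|\le C\lambda$. Decompose $y=y_0+y_1$ as in the proof of Lemma 5.1(iii), with $\tau=1$. The function $y_1+\sup|y_0|$ is admissible in (2.3), and gives a value of at most $C\lambda^2r$. This proves the first statement, and Lemma 2.1 gives the second. For all $r\ge1$, Lemma 5.1(ii) also gives

$$\sup|Z_{r,t}|\le C\lambda r^{1/2}.\tag{5.3}$$

(ii) Put $\beta=2k/(2k+1)$, so that $\|h\|_\infty\le r^\beta$. Consider a second window of radius $r'\le4r$ that contains $[t-r,t+r]$. For large $r$, outside an event of probability at most $Ce^{-r^\beta/C}$, we have $\lambda\le2r^\beta$ on this window. Both periodic solutions are then $Cr^\beta$-regular, and their data agree on $[t-r,t+r]$ up to a constant.

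By Lemma 2.2, their $L^2$-distance on $[t-r/2,t+r/2]$ is at most $Cr^2e^{-r^{1-\beta}/C}$. Their derivatives are bounded by $Cr^\beta$, so a bound of the same form holds for the supremum distance. On the exceptional event, and for bounded $r$, use (5.3). Thus the supremum distance has $L^q$-norm at most $C_qr^{-q}$.

Summing over dyadic radii shows that $Z_{2^jr,t}$ converges locally uniformly, both almost surely and in $L^q$, and that (2.4) holds. The comparison of nested windows shows that the limit does not depend on $r$ or $t$.

(iii) The construction commutes with shifts of the increments of $W$, so $Z$ is stationary and ergodic. The moments are finite by (2.4) and (5.3).

For windows of radii $2^j$ and $2^{j+1}$ centered at zero, the difference of the second components has a zero in each interval of length $C2^{j\beta}$, almost surely for large $j$. Its $k$th derivative on the smaller window is the difference of the first components. By (5.1), the second components therefore converge locally uniformly as well. Conditions (S1)–(S3) pass to the limit. $\square$

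PROOF OF LEMMA 2.4. *No atom.* Let $\mathcal C=\{R=0\}$. The function $R^{(k-1)}$ equals $-W$ plus a locally Lipschitz function. By Rolle's theorem, it vanishes at every accumulation point of $\mathcal C$. So at every density point $t$ of $\mathcal C$, the set

$$\{u>0:|W(t+u)-W(t)|\le u^{3/4}\}$$

has density one at zero. For fixed $t$, the expected density of this set in $(0,\varepsilon)$ tends to zero as $\varepsilon\downarrow0$. By Fatou's lemma and Fubini's theorem, $\mathcal C$ has Lebesgue measure zero almost surely. On each component of its complement, $Z$ is a polynomial of exact degree $k$. Hence $\{Z=0\}$ is a null set, and stationarity gives $P\{Z(0)=0\}=0$.

*Covariances.* The variables $Z_{t/2,0}(0)$ and $Z_{t/2,t}(t)$ are independent. By (2.4), the covariance in the definition of $\sigma_p^2$ decays faster than any power of $t$. Thus $\sigma_p^2<\infty$ and $\operatorname{Var}(S_T)/T\to\sigma_p^2$.

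Next, $Z_{r,0}(0)$ is the sum of $\{W(r)-W(-r)\}/(2r)$ and a variable that is independent of it. Gaussian integration by parts gives

$$\operatorname{Cov}\big(|Z_{r,0}(0)|^p,W(r)-W(-r)\big)=pE\big[|Z_{r,0}(0)|^{p-1}\operatorname{sgn}Z_{r,0}(0)\big]\to b_p.$$

Use this and (2.4), with $r=T^{1/4}$, at each $t\in[r,T-r]$. The remaining values of $t$ contribute $O(rT^{1/2})$. Hence $\operatorname{Cov}(S_T,W(T))/T\to b_p$.

*Positivity.* We now know that $\sigma_p^2-b_p^2=\lim\operatorname{Var}(S_T-b_pW(T))/T$. Let $h$ be smooth with support in $(0,\ell)$ and $\int h=0$. The variables

$$L_j=\exp\Big\{\int h(t-j\ell)\,dW(t)-\tfrac12\int h^2\Big\},\qquad 0\le j<T/\ell,$$

are independent and identically distributed. If $T$ is a multiple of $\ell$, they are uncorrelated with $W(T)$. Bessel's inequality gives

$$\sigma_p^2-b_p^2\ge\frac{\Gamma(h)^2}{\ell\operatorname{Var}L_0},\qquad\Gamma(h)=\int_{\mathbb R}\operatorname{Cov}(|Z(t)|^p,L_0)\,dt,$$

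where the integral converges absolutely by (2.4). By the Cameron–Martin theorem,

$$\Gamma(h)=\int_{\mathbb R}\big\{E|Z^h(t)|^p-E|Z(0)|^p\big\}\,dt.$$

It suffices to find one $h$ with $\Gamma(h)>0$. Take $h(t)=\ell^k\psi(t/\ell)$, where $\psi\ne0$ is smooth with support in $(0,1)$, $\int\psi=0$ and $|\psi^{(k)}|\le1/2$. Let $\ell$ be large, and put $r=(1+\|h\|_\infty)^{1+1/(2k)}$, which is of order $\ell^{k+1/2}$.

Let $z$ be the periodic solution for $W+\int_0^\cdot h$ on $[-r,r]$. Then $z-h$ is the first component of a solution on $I_r$ with data $(W,1,1+(-1)^kh^{(k)})$. With probability tending to one, $\lambda(W,I_r)\le\ell$. In that case $\int_{I_r}(z-h)^2\le C\ell^{2k}r$ by Lemma 2.3(i), and Lemma 2.1 gives $|z-h|\le C\ell$ on $(0,\ell)$. By (2.4) and $k\ge2$,

$$\int_0^\ell E|Z^h|^p\ge\ell^{kp+1}/C.$$

If $t$ is at distance $D\ge r$ from $(0,\ell)$, the periodic solutions on $[t-D,t+D]$ with and without $h$ coincide. By (2.4), such points contribute $O(1)$ to $\Gamma(h)$. Therefore

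$$\Gamma(h)\ge\ell^{kp+1}/C-C\ell^{k+1/2},$$

which is positive for large $\ell$. $\square$

PROOF OF LEMMA 3.1. In model (L), $H_n^2=O_p(n^{-4/5})$ for every log-concave $f$, by [6, 16].

In model (M) we use the standard argument for convex models (see [20]). Put $u=(\hat f_n-f)/(\hat f_n+f)$ and $Q=\int(\hat f_n-f)^2/(\hat f_n+f)$. Then $H_n^2\le Q$, $\int u^2dF\le Q$ and $\int u\,dF=-Q/2$. Comparing the likelihoods of $\hat f_n$ and $(\hat f_n+f)/2$ gives

$$0\le\int\log(1+u)\,dF_n\le\int u\,dF_n,$$

so that $Q\le2\int u\,d(F_n-F)$.

Define $x^*$ by $1-F(x^*)=n^{-2}$. With probability tending to one, there is no observation beyond $x^*$, and that region then contributes at most $n^{-2}$ to the last integral. Since $\int\sqrt f<\infty$, we have $f(x^*)\ge n^{-4}/C$. So $[0,x^*]$ splits into $O(\log n)$ intervals on which $f$ varies by a factor of at most two. On each of them $u$ has total variation at most $C$, because $\hat f_n$ is monotone.

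Now divide $[0,x^*]$ into $\lceil n^{1/3}\rceil$ cells of equal probability. By (2.6), $F_n-F$ has oscillation $O_\prec(n^{-2/3})$ on each cell. On each cell, write $u$ as its $F$-average plus a remainder. Bound the averages by the Cauchy–Schwarz inequality, and the remainders by integration by parts. This gives $Q\prec Q^{1/2}n^{-1/3}+n^{-2/3}$, and the lemma follows. $\square$

PROOF OF LEMMA 3.2. *Away from zero.* Put $\rho=n^{-1/(20(2k+1))}$. Let $f(x)\ge n^{-3/5}$, and in model (M) let $x\ge6\rho$. All statements are uniform in such $x$.

By (C2), the ratios $f/f(x)$ and $\kappa/\kappa(x)$ tend to one on $[x-6\rho,x+6\rho]$. By Lemma 3.1, for fixed $\varepsilon>0$ the part of this interval on which $|\hat f_n/f-1|>\varepsilon$ has length $O_\prec(n^{-1/15})=o_p(\rho)$. So each subinterval of length $\rho$ contains a point at which $|\hat f_n/f-1|\le\varepsilon$. By monotonicity of $\hat f_n$ in model (M), and by concavity of $\log\hat f_n$ in model (L), it follows that $\hat f_n/f(x)\to1$ in probability, uniformly on $[x-2\rho,x+2\rho]$.

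Thus $(z_x,R)$ is a solution on $I_{2s}$, where $s=\rho/\delta_x$. By (2.6) we have $\lambda(X,I_{2s})\prec1$; in model (M) this also uses that $a$ is monotone. Moreover,

$$\int_{I_{2s}}z_x^2\le CnH_n^2\prec n^{1/3},\qquad s^{2k+1}=\frac{n\rho^{2k+1}\kappa(x)^2}{f(x)}\ge n^{7/20-o(1)}.$$

Lemma 2.1 applies, and $s\ge4r$ for small $\eta$. This proves (i) in model (L), and for $x\ge6\rho$ in model (M).

*The value at zero.* From now on we consider model (M). The following bound is from [10]. Let $\tau$ be the smallest knot of $\hat f_n$. Then $\hat f_n(x)\ge\hat f_n(0)(1-x/\tau)^{k-1}$ on $[0,\tau]$. The equality $R_n(\tau)=0$ therefore gives $\hat f_n(0)\le kF_n(\tau)/\tau$. This is $O_p(1)$, because $f$ is bounded and $\sup F_n/F=O_p(1)$.

*An energy bound up to the boundary.* Rescale at $x=0$, write $z=z_0$, and put $T_0=6\rho/\delta_0$. Conditions (S1)–(S3) hold on $(0,6T_0)$, and $1/2\le m\le2$ there. The function $a$ is monotone, with $a\le2$ and $1/a\prec1$. By the first part, $z$ is $N$-regular on $(T_0,5T_0)$ with $N\prec1$.

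Let $T\le T_0$ be at least a fixed positive power of $n$, and suppose that $z$ is $N$-regular on $(T,5T)$ with $N\prec1$. We claim that

$$\int_0^{2T}z^2\prec T.\tag{5.4}$$

Choose a smooth $\chi$ with values in $[0,1]$, equal to one on $[0,2T]$ and to zero beyond $3T$, with $|\chi^{(j)}|\le CT^{-j}$. By (2.1), $R^{(j)}(0)=0$ for $j<k$. Integration by parts therefore produces no boundary terms, and

$$\int(\chi R)^{(k)}z=\int\chi R\,d\mu-\int\chi Rm\le0.$$

It follows that

$$\int\chi az^2\le\int\chi z\,dX+C\sum_{j<k}T^{j-k}\int_{2T}^{3T}|R^{(j)}||z|.\tag{5.5}$$

On $(T,5T)$, the function $R$ has a zero in each interval of length $N$, and $R^{(k-1)}$ has oscillation $O_\prec(1)$ on unit intervals. Interpolation at the zeros gives $R^{(j)}\prec1$ for $j<k$. So the sum in (5.5) is $O_\prec(1)$.

To bound $\int\chi z\,dX$, divide $(0,3T)$ into a first cell $(0,\delta^{2k}]$, dyadic cells up to $1$, and cells of unit length after that. There are $O(T+\log n)$ cells. On the first cell, $z\prec\delta^{-k}$, and the total variation of $X$ is $O_\prec(\delta^k)$. Its contribution is $O_\prec(1)$.

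On any other cell $J$, the oscillation of $X$ is $O_\prec(|J|^{1/2})$ by (2.6). By Lemma 5.1(ii), the supremum and the total variation of $\chi z$ on $J$ are at most $C(1+|J|^{-1/2}\|z\|_{L^2(J^*)})$. The intervals $J^*$ have bounded overlap. Summing over the cells, we get

$$\int\chi z\,dX\prec T+T^{1/2}\|z\|_{L^2(0,4T)}.$$

Since $\int_{2T}^{4T}z^2\prec T$ and $1/a\prec1$, inequality (5.5) now gives (5.4).

*Iteration.* Let $T^{1/2}\le t\le T$. By (5.4) and Lemma 5.1(ii), $z\prec t^k+T^{1/2}$ on $(t/2,3t/2)$. On the corresponding interval in the original scale, $\hat f_n-f\prec\rho^k+\delta^{k-1/2}$, so that $1/2\le a\le2$ there. Because $T\le t^2$, (5.4) allows us to apply Lemma 2.1 with center $t$ and radius $t/4$. Thus $z$ is $N$-regular on $(T^{1/2},5T)$, with $N\prec1$.

We may therefore repeat the argument with $T^{1/2}$ in place of $T$. After finitely many steps, $T\le r$. Hence $z$ is $N$-regular on $(r,5T_0)$ with $N\prec1$, and $\int_0^{Cr^2}z^2\prec r^2$ for every fixed $C$. Since $A_0^2\delta_0=f(0)/n$, this proves (ii). For $\delta r^2\le x\le6\rho$, the ratios $\delta_x/\delta_0$ and $A_x/A_0$ tend to one uniformly, which gives the remaining part of (i). $\square$
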